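\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{clm}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\fb}{\mathfrak{b}}
\begin{document}

\title[NLS below $L^2$]{Existence, Generic Continuous Dependence and Non-uniqueness for the Nonlinear Schr\"odinger Equation below $L^{2}$}
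\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $i\partial_tu+\Delta u=\pm|u|^\alpha u$ in $\R^N$, for any mass-subcritical power $0<\alpha<4/N$, with data in $H^s$, $s<0$. If $|s|$ is small, we prove a priori bounds in $H^s$, we construct a global solution for every datum, and we show that the flow extends continuously to a dense $G_\delta$ subset of $H^s$. On the other hand, if $N\ge2$, then for both signs and every $s<0$ a dense set of data has two different solutions, each of which is a limit of $L^2$ solutions. Thus $s=0$ is the exact lower threshold for well-posedness, although the scaling exponent is negative.
\end{abstract}
\maketitle
{\small{\bf Keywords:} Nonlinear Schr\"odinger equation; Continuous dependence; Negative Sobolev spaces; Non-uniqueness.}

\section{INTRODUCTION}

The subject of this paper is the Cauchy problem
\begin{equation}\label{nls}
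\left\{\begin{array}{l} i\partial_tu+\Delta u=\lambda|u|^\alpha u,\\ u(0,x)=\phi(x),\end{array}\right.
\end{equation}
with $\phi\in H^s(\R^N)$, $\lambda=\pm1$ and $0<\alpha<4/N$. These assumptions on $\lambda$ and $\alpha$ are kept throughout. The scaling exponent $s_c=N/2-2/\alpha$ is then negative.

\begin{defn}
A \emph{global solution in $H^s$} is a function $u\in C(\R,H^s)\cap L^{\alpha+2}_{loc}(\R\times\R^N)$ which satisfies \eqref{nls} in the sense of distributions. The space $C(\R,H^s)$ carries the topology of locally uniform convergence.
\end{defn}

The theory for $s\ge0$ starts from the following theorem of Tsutsumi.

\begin{thm}[\cite{Ts,Caz}]\label{known}
For $\phi\in L^2$, problem \eqref{nls} has a unique solution $\Phi(\phi)$ in $C(\R,L^2)\cap L^{\alpha+2}_{loc}(\R,L^{\alpha+2})$. The map $\Phi:L^2\to C(\R,L^2)$ is continuous.
\end{thm}

Solutions in $H^s$, $s>0$, were constructed by Cazenave and Weissler \cite{CW} and Kato \cite{Ka}. Continuity of the local flow in the $H^s$ norm itself is classical for $s=1$ (see \cite{Caz}). It was proved by Cazenave, Fang and Han \cite{CFH} for $0<s<\min\{1,N/2\}$, and by Dai, Yang and Cao \cite{DYC} for larger $s$ when the nonlinearity is smooth enough. The upper end of the range of $s$ has been studied by Pineau and Taylor \cite{PT}.

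We are interested in the lower end. Galilean invariance destroys \emph{uniform} continuity of the flow for $s<0$ (see \cite{KPV,CCT}), and for this reason \eqref{nls} is often called ill-posed below $L^2$. But this does not decide whether the flow is continuous. In fact the cubic equation on the line is globally well-posed for all $s>s_c=-1/2$, as Harrop-Griffiths, Killip and Vi\c{s}an \cite{HKV} showed by using complete integrability. A priori bounds below $L^2$ for that equation had been found by Koch and Tataru \cite{KT} and by Christ, Colliander and Tao \cite{CCT2}. For some other powers, well-posedness with $s<0$ holds for radial data (see \cite{KMMV,BDSW} and their references). Norm inflation, which does exclude continuity, is known for sufficiently negative $s$ (see \cite{CCT,CDS}).

For general data and $s<0$ close to $0$, it appears to have been unknown, outside the integrable case, whether solutions exist and whether they depend continuously on the data. We answer the first question in all dimensions and the second for $N\geq2$.

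\begin{thm}\label{th1}
Let $N\ge1$. There is $\sigma=\sigma(N,\alpha)\in(0,1)$ such that the following holds for $-\sigma<s<0$.

$(i)$ For all $R,T>0$, the norm $\|\Phi(\phi)\|_{L^\infty((-T,T),H^s)}$ is bounded uniformly over $\phi\in L^2$ with $\|\phi\|_{H^s}\le R$.

$(ii)$ If $\phi_n\in L^2$ and $\phi_n\to\phi$ in $H^s$, then a subsequence of $\Phi(\phi_n)$ converges in $C(\R,H^s)\cap L^{\alpha+2}_{loc}(\R\times\R^N)$ to a global solution with datum $\phi$. In particular every $\phi\in H^s$ has a global solution.

$(iii)$ There is a dense $G_\delta$ set $\mathcal R\subset H^s$, containing $L^2$, such that $\Phi$ extends to a map $\mathcal R\to C(\R,H^s)$ which is continuous for the $H^s$ topology.
\end{thm}

So there is no norm inflation just below $L^2$. Our main result says that the problem is ill-posed all the same.

\begin{thm}\label{th2}
Let $N\ge2$ and $s<0$. For a dense set of $\phi\in H^s$ there are two sequences $\phi_n^\pm\in C_c^\infty(\R^N)$ with the following properties.

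$(i)$ $\phi_n^\pm\to\phi$ in $H^s$, and $\phi_n^+-\phi_n^-\to0$ in $L^2$.

$(ii)$ $\Phi(\phi_n^\pm)\to u^\pm$ in $C(\R,H^s)\cap L^{\alpha+2}_{loc}(\R\times\R^N)$, where $u^+$ and $u^-$ are global solutions with the same datum $\phi$.

$(iii)$ There is no $T>0$ such that $u^+=u^-$ on $[0,T]$.
\end{thm}

Together with the results recalled above, this locates the threshold.

\begin{cor}
Let $N\ge2$ and $s\le1$. Problem \eqref{nls} is locally well-posed in $H^s$ if and only if $s\ge0$. More precisely, if $s<0$, $\mathcal O\subset H^s$ is open and nonempty, and $T>0$, then $\Phi|_{\mathcal O\cap C_c^\infty}$ has no continuous extension $\mathcal O\to\mathcal D'((0,T)\times\R^N)$.
\end{cor}

\begin{rem}
By \cite{HKV}, Theorem \ref{th2} is false for $N=1$, $\alpha=2$. We do not treat uniqueness for the other powers on the line, and we do not determine the best $\sigma$. Non-uniqueness on the circle was obtained in \cite{Ch,Pe} for generalized solutions whose nonlinearity is defined by a limiting procedure. In Theorem \ref{th2} the nonlinearity is a locally integrable function.
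\end{rem}

Theorem \ref{th1} comes from the observation that $|P_Ku|$ varies more slowly than $P_Ku$, where $P_K$ cuts off the frequencies above $K$. Hence almost no mass crosses the frequency $K$. We prove this with Tao's bilinear restriction theorem \cite{Tao} and a pointwise dichotomy of the type introduced by Bourgain and Guth \cite{BG}.

For Theorem \ref{th2} we take a sum of wave packets of rapidly increasing speeds. Each packet is a large piece of a periodic wave, which a four-wave resonance makes unstable for either sign of $\lambda$. Packet $k+1$ crosses packet $k$ at a relative speed of order $V$. The unstable mode of the former excites that of the latter with strength about $1/V$, and packet $k$ amplifies this signal before it crosses packet $k-1$. In this way a vanishing perturbation reaches bounded frequencies in arbitrarily short time. Such an inverse cascade of errors was proposed for fluids by Lorenz \cite{Lo}, and lacunary inverse cascades were used for the Navier--Stokes equations by Coiculescu and Palasek \cite{CP}.

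The main difficulty is that the used packets evolve in a way that we cannot describe, and that they radiate, because $|u|^\alpha u$ is not smooth. A variant of Bourgain's high-low decomposition \cite{Bo} bounds their influence by $V^{-\mu}$ for any $\mu<\min\{2,1+\alpha\}$. This suffices because our periodic wave grows faster than $1/\mu$ times the rate allowed by Gronwall's inequality. The approximate solutions are built by the method of Grenier \cite{Gr}.

Section 2 contains notation and preliminary estimates. Theorem \ref{th1} is proved in Section 3, and Theorem \ref{th2} in Section 4.

\section{Notation and preliminary knowledge}

\subsection{Some notation}
Put $F(z)=|z|^\alpha z$. Its differential is $F'(z)w=F_zw+F_{\bar z}\bar w$, with $F_z=(1+\frac\alpha2)|z|^\alpha$ and $F_{\bar z}=\frac\alpha2|z|^{\alpha-2}z^2$. We write
\[p=\alpha+2,\quad p_*=2+\tfrac4N,\quad \alpha_1=\min\{1,\alpha\},\quad \cS=i\partial_t+\Delta,\quad \cE(u)=\cS u-\lambda F(u).\]
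Thus $2<p<p_*$. The letter $I$ denotes a compact interval of length at most $1$. The norm of $L^2(\R^N)$ is $\|\cdot\|$, and that of $L^r(I\times\R^N)$ is $\|\cdot\|_r$. Note that $\||u|^\alpha v\|_{p'}\le\|u\|_p^\alpha\|v\|_p$. For $u\in C(I,L^2)$ let
\[\|u\|_{\cX(I)}=\|u\|_{L^\infty L^2}+\|\cS u\|_{p'},\qquad \|u\|_{\cY(I)}=\|u\|_{L^\infty L^2}+\|u\|_p.\]

Fix $\chi\in C_c^\infty(\{|\xi|<2\})$ with $0\le\chi\le1$ and $\chi=1$ for $|\xi|\le1$. For dyadic $K$ let $P_K=\chi(D/K)$ and $u_K=P_Ku$. Unspecified \emph{exponents} $c,C>0$ depend only on $N$ and $\alpha$, and may change from line to line.

\subsection{Properties of the Schr\"odinger group}
We have $L^{p'}\subset L^2+L^{p_*'}$. So Strichartz's estimates (see \cite{Caz}) and H\"older's inequality give $\theta>0$ such that, for $t_0\in I$,
\begin{equation}\label{str}
\|u\|_{L^\infty L^2}+\|u\|_{p_*}+|I|^{-\theta}\|u\|_p\lesssim\|u(t_0)\|+\|\cS u\|_{L^1L^2+L^{p'}}.
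\end{equation}
The local smoothing estimate \cite{CS,Sj,Ve} states that, for a ball $B_R$ of radius $R$,
\begin{equation}\label{kato}
\||D|^{1/2}e^{it\Delta}f\|_{L^2(\R\times B_R)}\lesssim R^{1/2}\|f\|.
\end{equation}
Call two functions \emph{$d$-separated} if their spatial Fourier transforms are supported in balls of radius $d/4$ whose centers are at distance $d$. After a scaling and a Galilean transformation, the theorem of Tao \cite{Tao} states that for such functions
\begin{equation}\label{tao}
\|e^{it\Delta}f\,e^{it\Delta}g\|_{L^r(\R\times\R^N)}\lesssim d^{\,N-\frac{N+2}r}\|f\|\|g\|,\qquad r>\tfrac{N+3}{N+1}.
\end{equation}
For $N=1$ this is classical.

\begin{lem}\label{lin}
$(i)$ If $u,v\in\cX(I)$ are $d$-separated and $d\ge1$, then
\[\|\min(|u|,|v|)\|_p\lesssim d^{-c}(\|u\|_\cX+\|v\|_\cX).\]
$(ii)$ Let $\Pi=\varphi(D/K)$, where $\varphi$ is a Schwartz function with $\varphi(0)=1$, and let $K\ge R$. Then
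\[\|1_{B_R}(1-\Pi)u\|_p\lesssim(R/K)^c\|u\|_\cX.\]
If $\cS w=(1-\Pi)(1_{B_R}g)$ and $w$ vanishes at the left endpoint of $I$, then $\|w\|_\cY\lesssim(R/K)^c\|g\|_{p'}$.
\end{lem}
\begin{proof}
Consider first free waves of norm at most $1$. Take $\frac{N+3}{N+1}<r<\frac{N+2}N$ in \eqref{tao}. Then $\min(|u|,|v|)$ is $O(d^{-c})$ in $L^{2r}$, and it is bounded in $L^2\cap L^{p_*}$. By \eqref{kato}, $1_{B_R}(1-\Pi)u$ is $O((R/K)^{1/2})$ in $L^2$, and it is bounded in $L^{p_*}$. Interpolation gives both bounds in $L^p$.

Now let $\|u\|_\cX\le1$. As in \cite{CK}, cut $I$ into $J$ intervals on each of which $\|\cS u\|_{p'}\le J^{-1/p'}$. On each interval replace $u$ by the free wave with the same initial value. This preserves the Fourier support, and by \eqref{str} it changes $u$ by $O(J^{1/p-1/p'})$ in $L^p$. Doing the same for $v$, we get the bound $Jd^{-c}+J^{1/p-1/p'}$ in $(i)$, and we optimize in $J$. The first estimate in $(ii)$ follows in the same way. The second follows by duality.
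\end{proof}

\subsection{Properties of the nonlinearity}
This subsection is needed only for Theorem \ref{th2}. We assume $N\ge2$, so that $\alpha<2$.

For $0\le\rho\le1$ let $\beta(\rho)\in\R$ be the Fourier coefficient of $e^{iz}$ in $F_{\bar z}(1+\rho e^{iz})$. The function $\beta$ is continuous, $\beta(0)=0$, and
\[\beta(1)=\frac\alpha2\,2^\alpha\int_0^1\sin^\alpha\frac{\pi y}2\,dy>\frac\alpha2\,2^\alpha\max\Big\{\frac12,\frac1{1+\alpha}\Big\}.\]
We can therefore fix $1<\mu<\min\{2,1+\alpha\}$, $0<\rho_0<1$ and $0<b<1/20$ such that
\begin{equation}\label{key}
\beta_0:=|\beta(\rho_0)|=\max_{[0,\rho_0]}|\beta|,\qquad\Big(\frac\alpha2+b\Big)2^\alpha\frac{1+b}{(1-b)\beta_0}\le\mu-3b.
\end{equation}

Let $\delta_hv=v(\cdot+h)-v$ and $\delta_h^2v=\delta_hv+\delta_{-h}v$. We use the norm $[v]=\|v\|+\sup_{|h|\le1}|h|^{-\mu}\|\delta_h^2v\|$ of $B^\mu_{2,\infty}$. It controls $\|v\|_{H^1}$ and $K^\mu\|v-v_K\|$. With $U=|v|+|v(\cdot+h)|+|v(\cdot-h)|$, the H\"older continuity of $F'$ gives
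\begin{equation}\label{second}
|\delta_h^2F(v)|\lesssim U^\alpha|\delta_h^2v|+U^{\alpha+1-\mu}(|\delta_hv|+|\delta_{-h}v|)^\mu.
\end{equation}

Finally define $h(A,B)$, for $A>0$ and $B\geq0$, by
\[\frac1{2\pi}\int_0^{2\pi}F(z+Be^{iy})\,dy-F(z)=z\,h(|z|,B).\]
The right side is read as $0$ when $z=0$. The function $h$ is real and homogeneous of degree $\alpha$. We have $|h(1,B)|\lesssim B$ for $B\le1$ and $|h(1,B)|\lesssim B^\alpha$ for $B\ge1$. In particular $|h(A,B)|\lesssim B^{\alpha_1}$ for $A,B\le1$. The binomial series shows that
\begin{equation}\label{H}
h(A,B)=B^\alpha H(A^2/B^2)-A^\alpha\qquad(A<B),
\end{equation}
where $H$ is holomorphic in the unit disc and $H(0)=1+\alpha/2$.

\section{PROOF OF THEOREM \ref{th1}}

\begin{lem}\label{comm}
Let $u\in\cX(I)$ and $\varphi\in C_c^\infty(\{|\xi|<2\})$. For dyadic $K\ge1$,
\[\big\|\varphi(D/K)F(u)-|u_{32K}|^\alpha\varphi(D/K)u\big\|_{p'}\lesssim\sum_{K'\ge32K}(K')^{-c}\|u_{K'}\|_\cX^{\alpha+1}.\]
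\end{lem}
\begin{proof}
Let $v=u_K$ and $\kappa=K^{1-\delta}$, with $\delta>0$ small. A smooth partition of unity in frequency gives $v=\sum v_\omega$. Here $\omega$ runs over $O(K^{N\delta})$ points of $\kappa\mathbb Z^N$, and $v_\omega$ has frequencies within $O(\kappa)$ of $\omega$. We have
\[\nabla v=i\sum\omega v_\omega+\kappa\,\mathfrak m(D/\kappa)v,\]
where $\mathfrak m$ is smooth and periodic, so that $\mathfrak m(D/\kappa)$ is bounded on $L^p$. All the $|v_\omega|$ are dominated by the convolution of $|v|$ with one $L^1$ kernel. Hence $\|\max_\omega|v_\omega|\|_p\lesssim\|v\|_p$.

At a given point choose $\omega_0$ for which $|v_{\omega_0}|$ is largest. Then
\begin{align*}
|\nabla|v||\le|\nabla v-i\omega_0v|\lesssim{}&\kappa|\mathfrak m(D/\kappa)v|+\kappa\max_\omega|v_\omega|\\
&+K\sum_{|\omega-\omega'|\gg\kappa}\min(|v_\omega|,|v_{\omega'}|).
\end{align*}
By Lemma \ref{lin}$(i)$ the last term is $O(K^{1+2N\delta}\kappa^{-c}\|v\|_\cX)$ in $L^p$. For small $\delta$ we obtain $\|\nabla|u_K|\|_p\lesssim K^{1-c}\|u_K\|_\cX$, and therefore
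\[\|\delta_h|u_K|^\alpha\|_{p/\alpha}\lesssim(|h|K^{1-c})^{\alpha_1}\|u_K\|_\cX^\alpha.\]
Writing a commutator in terms of the convolution kernel, we deduce that for each $\psi\in C_c^\infty$
\begin{equation}\label{c1}
\big\|[\psi(D/K),|u_K|^\alpha]w\big\|_{p'}\lesssim K^{-c}\|u_K\|_\cX^\alpha\|w\|_p.
\end{equation}

By \eqref{c1}, the function $P_{K/32}(F(u_K)-F(u_{K/2}))$ differs from
\[(|u_K|^\alpha-|u_{K/2}|^\alpha)u_{K/32}\]
by $O(K^{-c}\|u_K\|_\cX^{\alpha+1})$ in $L^{p'}$. The displayed product is bounded by a constant times
\[(|u_K|+|u_{K/2}|+|u_{K/32}|)^{\alpha+1-\alpha_1}\min(|u_K-u_{K/2}|,|u_{K/32}|)^{\alpha_1}.\]
Now $u_K-u_{K/2}$ is a sum of $O(1)$ pieces, each $d$-separated from $u_{K/32}$ for some $d\sim K$. So Lemma \ref{lin}$(i)$ yields
\begin{equation}\label{c2}
\|P_{K/32}(F(u_K)-F(u_{K/2}))\|_{p'}\lesssim K^{-c}\|u_K\|_\cX^{\alpha+1}.
\end{equation}
To finish, write $F(u)=F(u_{32K})+\sum_{K'\ge64K}(F(u_{K'})-F(u_{K'/2}))$. Apply \eqref{c1} to the first term and \eqref{c2} to the others.
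\end{proof}

\begin{prop}\label{apriori}
There are $\sigma\in(0,1)$ and $C_*\geq1$ with the following property. Let $\phi\in L^2$ and $u=\Phi(\phi)$. Suppose that for all dyadic $K\ge K_0$
\[\|P_K\phi\|\le m_K,\qquad C_*\le m_K\le K^\sigma,\qquad m_{2K}\le2m_K.\]
Then, on $I=[0,1]$, for $K\ge K_0$ and $\varphi\in C_c^\infty(\{|\xi|<2\})$,
\begin{gather}
\|u_K\|_\cX\lesssim m_K^C,\qquad\big\|(\cS-\lambda|u_{32K}|^\alpha)\varphi(D/K)u\big\|_{p'}\lesssim K^{-c},\label{a1}\\
\big|\|\varphi(D/K)u(t)\|^2-\|\varphi(D/K)\phi\|^2\big|\lesssim K^{-c}.\label{a2}
\end{gather}
If moreover $\|(P_{32K}-P_K)\phi\|\le K^{-1/2}$ for some $K\ge K_0$, then for this $K$
\begin{equation}\label{gap}
\|\cE(u_K)\|_{p'}\lesssim K^{-c}.
\end{equation}
\end{prop}
\begin{proof}
Let $A(T)$ be the supremum of $m_K^{-1}\|u_K\|_{\cX(I)}$ over $K\ge K_0$ and over $I\subset[0,T]$ with $|I|\le m_K^{-1/\theta}$. Since $u\in\cX([0,1])$, the function $A$ is finite and continuous, and $A(0)\le1$.

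Suppose that $A(T)\le3$. Adding up intervals gives
\[\|u_K\|_{\cX([0,T])}\lesssim m_K^{1+1/\theta}\le K^{C\sigma}.\]
If $\sigma$ is small, Lemma \ref{comm} now gives \eqref{a1} on $[0,T]$. The potential $\lambda|u_{32K}|^\alpha$ is real, so \eqref{a2} follows on $[0,T]$.

Let $|I|\le m_K^{-1/\theta}$. Then $I$ is a union of $O(1)$ intervals of length at most $m_{32K}^{-1/\theta}$, so $\|u_{32K}\|_p\lesssim1$ on $I$ by \eqref{str}. Hence \eqref{a1} and \eqref{a2} give $\|u_K\|_{\cX(I)}\le m_K+O(1)$. This is at most $2m_K$ if $C_*$ is large. Thus $A(T)\le2$, and by continuity $A(1)\le2$.

Under the last hypothesis, \eqref{a2} shows that $u_{32K}-u_K$ is $O(K^{-c})$ in $L^\infty L^2$. It is $O(K^{C\sigma})$ in $L^{p_*}$. After decreasing $\sigma$, interpolation gives $\|(|u_{32K}|^\alpha-|u_K|^\alpha)u_K\|_{p'}\lesssim K^{-c}$. So \eqref{gap} follows from \eqref{a1}.
\end{proof}

\emph{Proof of Theorem \ref{th1}.} By iteration, time reversal and a diagonal argument, it suffices to work on $[0,1]$. Recall that $\|f\|_{H^s}^2\sim\sum_{K\ge1}K^{2s}\|P_Kf\|^2$ for $s<0$. On a bounded subset of $H^s$, Proposition \ref{apriori} applies with $m_K=K^\sigma$ and a fixed $K_0$. Summing \eqref{a2} proves $(i)$.

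Let $\phi_n\to\phi$ in $H^s$ and $u_n=\Phi(\phi_n)$. By \eqref{a2}, $(1-P_K)u_n(t)\to0$ in $H^s$ as $K\to\infty$, uniformly in $n$ and $t$. By \eqref{a1} and Bernstein's inequality, $\partial_tP_Ku_n$ is bounded in $L^{p'}_tL^2_x$ for each $K$. The local mass identity for \eqref{a1}, with a cutoff at scale $R$, gives
\[\limsup_{R\to\infty}\ \sup_{n,t}\|1_{|x|>R}P_Ku_n(t)\|\lesssim K^{-c}.\]
Since $P_{K'}=P_{K'}P_K$ for all $K>K'$, the left side is in fact zero for each $K$. By the theorems of Rellich and Ascoli, a subsequence converges in $C([0,1],H^s)$ to some $u$.

Lemma \ref{lin}$(ii)$ and \eqref{a1} give
\[\|1_{B_R}(P_K-P_{K/2})u_n\|_p\lesssim(R/K)^cK^{C\sigma},\]
which is summable in $K$ if $\sigma$ is small. So the convergence also holds in $L^p([0,1]\times B_R)$ for every $R$, and $u$ solves \eqref{nls}. This proves $(ii)$.

Suppose in addition that $\phi\in L^2$. We may then use
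\[m_K=C_*+\|\phi\|+CK^{|s|}\|\phi_n-\phi\|_{H^s}.\]
Letting $n\to\infty$ in \eqref{a1}, we find $\sup_K\|u_K\|_p<\infty$. Hence $u\in L^p$ and $F(u)\in L^{p'}$. By \eqref{str} and Theorem \ref{known}, $u=\Phi(\phi)$.

Let $\mathcal R$ be the set of points of $H^s$ at which $\Phi$, defined on the dense subset $L^2$, has oscillation zero. It is a $G_\delta$ set, and we have just shown that it contains $L^2$. Since $C(\R,H^s)$ is a complete metric space, $\Phi$ extends continuously to $\mathcal R$. This proves $(iii)$.\qed

\section{PROOF OF THEOREM \ref{th2}}

In this section $N\ge2$. We may assume that $-\sigma<s<0$, since the theorem for one $s$ implies it for all smaller $s$. The proof has four steps:

\noindent Step I. Stability, collision and separation of two packets;

\noindent Step II. An unstable periodic wave;

\noindent Step III. Construction of the packets;

\noindent Step IV. The cascade.

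\medskip
\noindent\textbf{Step I. Stability, collision and separation of two packets.}

\begin{lem}\label{stab}
Let $u,U\in\cX(I)$, where $I=[t_0,t_1]$, and let $|U|^\alpha\le A$ with $A\ge1$. Suppose that $\|u(t_0)-U(t_0)\|+\|\cE(u)\|_{p'}+\|\cE(U)\|_{p'}\le\eta_0$. Then
\[\|u-U\|_{L^\infty L^2}\lesssim\eta_0e^{(\alpha/2+b)A|I|},\]
provided that the right side is smaller than a fixed constant.
\end{lem}
\begin{proof}
The difference $w=u-U$ satisfies $\cS w=\lambda F'(U)w+E_1+E_2$, where $|E_1|\le\frac b4A|w|$ and $|E_2|\lesssim|w|^{\alpha+1}+|\cE(u)|+|\cE(U)|$. Consider a subinterval of length at most $1/A$, at the start of which $\|w\|=r$ is small. On it $\|w\|_\cY\lesssim r+\eta_0$, by \eqref{str} and Gronwall's inequality.

Let $w_2$ be the Duhamel integral of $E_2$ on this subinterval, and let $w_1=w-w_2$. Then $\|w_2\|_\cY\lesssim r^{1+\alpha}+\eta_0$. Since $F_z$ is real and $|F_{\bar z}(U)|\le\alpha A/2$,
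\[\tfrac d{dt}\|w_1\|\le(\tfrac\alpha2+\tfrac b4)A\|w_1\|+O(A\|w_2\|).\]
So $\|w\|\le e^{(\alpha+b)/2}r+O(\eta_0)$ on the subinterval. Iteration gives the lemma.
\end{proof}

For a unit vector $\nu$ and $V\ge1$, consider the Galilean symmetry
\[\cG v(t,x)=e^{i\Psi}v(t,x-2Vt\nu),\qquad\Psi=V\nu\cdot x-V^2t.\]
In the next two lemmas $m\ge2$, and $C_0=C_0(N,\alpha)$ is a sufficiently large constant.

\begin{lem}[Collision]\label{kick}
Let $V\ge m^{C_0}$, $t_0=m/V$ and $I=[-t_0,t_0]$. Let $f,g$ be supported in $|x|\le m$, with norms at most $m$ in $C^2(I\times\R^N)$, and let $u\in\cX(I)$. Suppose that $\|(u-f-\cG g)(-t_0)\|$ and the $L^{p'}$ norms of $\cE(u),\cE(f),\cE(g)$ are at most $V^{-2}$. Then at time $t_0$
\[\|u-(f+V^{-1}\cK_1)-\cG(g+V^{-1}\cK_2)\|\le m^CV^{-\mu},\]
where
\[\cK_1(x)=-\frac{i\lambda}2f(t_0,x)\int_\R h\big(|f(t_0,x)|,|g(0,x+r\nu)|\big)\,dr\]
and $\cK_2$ is obtained by exchanging $f$ and $g$. Moreover $[\cK_i]\le m^C$.
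\end{lem}
\begin{proof}
The last bound follows from \eqref{second} and the definition of $h$. Put $w=u-f-\cG g$ and $G=F(f+\cG g)-F(f)-F(\cG g)$. We have $\|G\|_{L^1L^2}\le m^C/V$ and
\[\|F(u)-F(f+\cG g)\|_{L^1L^2+L^{p'}}\lesssim m^\alpha t_0\|w\|_\cY+\|w\|_\cY^{1+\alpha}.\]
By \eqref{str} and a continuity argument, $\|w\|_\cY\le m^C/V$. Therefore
\[w(t_0)=-i\lambda\int_Ie^{i(t_0-t)\Delta}G(t)\,dt+O_{L^2}(m^CV^{-\mu}).\]

Expand $G=\sum_nG_ne^{in\Psi}$, treating $\Psi$ as an independent angle. By Parseval's identity,
\[\sum_n\|G_n(t)\|_{H^1}^2\le m^C,\qquad\|\partial_tG_n(t)\|\le m^CV.\]
Let $n\ne0,1$. The parts of the $G_n$ with $|\xi|>|n|V/100$ contribute at most a constant times $\sum(|n|V)^{-1}\|\nabla G_n\|_{L^1L^2}\le m^CV^{-2}$. For the remaining frequencies, $|\xi+nV\nu|^2-nV^2\ge n^2V^2/4$. One integration by parts in $t$ bounds their contribution by $m^Cn^{-2}V^{-2}$, which is summable.

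Next, $G_0=f\,h(|f|,|g(t,x-2Vt\nu)|)$, and $[G_0(t)]\le m^C$ by \eqref{second}. Replacing $e^{i(t_0-t)\Delta}$ by the identity costs $m^Ct_0^{1+\mu/2}\le m^CV^{-\mu}$. Freezing the time argument of $f$ at $t_0$, and the first argument of $g$ at $0$, costs $m^Ct_0^2$. The substitution $r=-2Vt$ then gives $\cK_1/V$. The term $n=1$ is treated in the same way after applying $\cG^{-1}$.
\end{proof}

\begin{lem}[Separation]\label{sep}
Let $I=[t_0,t_1]\subset(0,1]$, $Vt_0\ge m^{C_0}$, $V\le e^m$ and $\eta_0\le m^{-C_0}$. Let $\psi_1,\psi_2$ be supported in $|x|\le m$, with $[\psi_i]\le m$. Suppose that $u\in\cX(I)$ and
\[\|(u-\psi_1-\cG\psi_2)(t_0)\|+\|\cE(u)\|_{p'}\le\eta_0.\]
Then there are $v_1,v_2\in\cX(I)$ with $v_i(t_0)=\psi_i$, $\|v_i\|_{L^\infty H^1}\le m^C$ and
\[\|\cE(v_i)\|_{p'}+\|u-v_1-\cG v_2\|_\cY\le m^C(\eta_0+V^{-\mu}).\]
\end{lem}
\begin{proof}
Let $m\ll R\ll K$ be powers of $m$, to be chosen. Let $B=\{|x|<R\}$, and let $\Pi$ be convolution with a standard mollifier supported in $|x|\le1/K$. Define $v_1,v_2$ by $v_i(t_0)=\psi_i$ and
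\begin{gather*}
\cE(v_1)=\Pi(1_BG),\qquad\cE(v_2)=\Pi(1_B\cG^{-1}G),\\
G=\lambda\big(F(u)-F(v_1)-F(\cG v_2)\big).
\end{gather*}
By \eqref{str} this system is locally solvable by contraction, and the solution continues as long as its $L^2$ norm is bounded. We work on an interval $[t_0,t]$ on which
\begin{equation}\label{boot}
\|G\|_{p'}\le K^{-N-2},
\end{equation}
and we shall improve this bound. Let $v$ be $v_1$ or $v_2$. The forcing $\cE(v)$ is supported in $|x|\le R+1$. It is $O(1/K)$ in $L^1H^1$, and it is $O(1)$ in $L^{p'}W^{2,p'}$.

\emph{Localization.} We use the mass, energy and variance identities for the forced equation. Since $\alpha<4/N$, the Gagliardo--Nirenberg inequality shows that mass and energy control the $H^1$ norm. We get $\|v(t)\|_{H^1}+\|xv(t)\|\le m^C$, with $C$ independent of $R$ and $K$. Hence $\|v\|_p\le m^C$ and $\|1_{|x|>R/2}v\|_p\le m^CR^{-c}$. Choose first $R$ and then $K$ so that
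\begin{equation}\label{small}
\|1_{|x|>R/2}v\|_p\ll1,\qquad(\|v_1\|_p+\|v_2\|_p)^\alpha(R/K)^c\ll1.
\end{equation}

\emph{Regularity.} Let $|h|\le1$ and let $U$ be as in \eqref{second}. Suppose that $z\in\cX$ and $|\cS z|\lesssim U^\alpha|z|+|E|$. Write $z=1_{B^c}z+1_B(1-\Pi)z+1_B\Pi z$. By \eqref{small} and Lemma \ref{lin}$(ii)$, the first two terms can be absorbed. Thus
\[\|z\|_\cX\lesssim\|z(t_0)\|+\|E\|_{p'}+m^C\|\Pi z\|_p.\]
Now $\|\Pi\delta_h^jv\|_p\lesssim(K|h|)^j\|v\|_p$ for $j=1,2$. Taking $z=\delta_hv$ gives $\|\delta_hv\|_\cX\le m^C|h|$. Taking $z=\delta_h^2v$ and using \eqref{second} then gives $[v(t)]\le m^C$.

\emph{Tails.} Put $r=\pm\nu\cdot x/(Vt)$, with either sign. If $C_0$ is large, the forcing and the initial value of $v$ vanish where $r\ge1/4$. Let $\varphi$ increase from $0$ to $1$, with $\varphi'=\omega^2$ and $\omega\in C_c^\infty((1/4,1/2))$. The local mass identity gives
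\begin{align*}
\frac d{dt}\int\varphi(r)|v|^2&=\frac1{Vt}\int\omega(r)^2\big(-Vr|v|^2\pm2\Im(\bar v\,\partial_\nu v)\big)\\
&\le\frac1{Vt}\int\Big(2|\xi|-\frac V4\Big)|\widehat{\omega(r)v}|^2\,d\xi\lesssim\frac{V^{-2\mu}}t[v(t)]^2.
\end{align*}
Since $\log(1/t_0)\le\log V\le m$, it follows that $\|1_{r\ge1/2}v\|\le m^CV^{-\mu}$. Apply the inequality $\|\nabla f\|\lesssim V\|f\|+V^{1-\mu}[f]$ to a cutoff of $v$. It gives $\|1_{r\ge3/4}\nabla v\|\le m^CV^{1-\mu}$.

Let $\tilde\varphi$ be smooth, equal to $0$ for $r\le3/4$ and to $1$ for $r\ge1$. Then $z=\tilde\varphi(r)v$ satisfies
\[|\cS z|\lesssim|v|^\alpha|z|+t^{-1}1_{r\ge3/4}(|v|+V^{-1}|\nabla v|).\]
The last term is at most $m^CV^{-\mu}$ in $L^1L^2$. By \eqref{str} and \eqref{small}, $\|z\|_p\le m^CV^{-\mu}$. Use this for $v_1$ with the sign $+$ and for $v_2$ with the sign $-$. We obtain
\begin{equation}\label{tail}
\|\min(|v_1|,|\cG v_2|)\|_p\le m^CV^{-\mu}.
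\end{equation}

\emph{The remainder.} Let $w=u-v_1-\cG v_2$, and let $\Omega$ be the complement of the disjoint balls $B$ and $B+2Vt\nu$. Then
\begin{gather*}
\cS w=\cE(u)+1_\Omega G+(1-\Pi)(1_BG)+\cG(1-\Pi)(1_B\cG^{-1}G),\\
|G|\lesssim(|v_1|+|\cG v_2|+|w|)^\alpha\big(|w|+\min(|v_1|,|\cG v_2|)\big).
\end{gather*}
From Lemma \ref{lin}$(ii)$, \eqref{small}, \eqref{tail} and a continuity argument we get $\|w\|_\cY\lesssim\eta_0+m^CV^{-\mu}$. Hence $\|G\|_{p'}\le m^C(\eta_0+V^{-\mu})$. For large $C_0$ this improves \eqref{boot}. So all the estimates hold on the whole of $I$.
\end{proof}

\medskip
\noindent\textbf{Step II. An unstable periodic wave.}

Let $\epsilon>0$ be small, $d\in\R$ and $\varkappa\ge2$. For $y\in\T^2=(\R/2\pi\mathbb Z)^2$ put
\[\bq=\epsilon d\,e_1+(\varkappa^2-\epsilon^2d^2)^{1/2}e_2,\qquad\nabla_y=e_1\partial_{y_1}+\bq\,\partial_{y_2}.\]
We study the equation
\begin{equation}\label{torus}
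i\partial_tW+\nabla_y^2W=\lambda\epsilon F(W).
\end{equation}
Let $\cH_1\subset L^2(\T^2)$ be spanned by the modes $e^{in\cdot y}$ with $|n_1-n_2|=1$, and let $\cH_0=\cH_1^\perp$. For the cubic equation, small waves of the following kind are studied in \cite{GH}.

\begin{lem}\label{wave}
Given $0<\delta<1/2$, one can choose $\epsilon$ and $d$ so that the following holds, uniformly for $\varkappa\ge2$, $0<a\le1$ and $0\le\rho\le\rho_0$. Equation \eqref{torus} has a solution
\[W_0=ae^{-i\omega t}Q(y_1+y_2-\mathsf ct),\qquad\tfrac{1-\rho_0}2\le|Q|\le\tfrac{3+\rho_0}2.\]
Here $Q\in C^\infty(\T)$, $\omega$ and $\mathsf c-|e_1+\bq|^2$ are smooth functions of $(a^\alpha,\rho)$ with bounded derivatives, and $Q=1$ if $\rho=0$. The linearized flow $S(t,t')$ preserves $\cH_0$ and $\cH_1$. There is $\gamma=\gamma(\varkappa)$, with $|\gamma-\epsilon\beta_0|\le\delta\epsilon\beta_0$, such that for $t\ge t'$:

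$(i)$ In each $H^{2j}(\T^2)$, the norm of $S(t,t')$ is $O(1+t-t')$ on $\cH_0$ and $O(e^{(1+\delta)\gamma(t-t')})$ on $\cH_1$. If $\rho=0$, it is $O(e^{\delta\gamma(t-t')})$.

$(ii)$ Let $(a,\rho)=(1,\rho_0)$, $|\zeta|=1$ and $w(t)=S(t,t')[-2i\lambda W_0(t')\Re(\zeta e^{iy_2})]$. For large $t-t'$, the Fourier coefficient of $e^{iy_1}$ in $|W_0|^{\alpha-2}\Re(\overline{W_0}w)$ has modulus $\gtrsim e^{\gamma(t-t')}$.
\end{lem}
\begin{proof}
\emph{Existence.} Let $\kappa=|e_1+\bq|^2=1+\varkappa^2+2\epsilon d$. We look for $Q$ with real Fourier coefficients and with $Q_0=1$, $Q_1=\rho$. Denote the coefficients of $F(Q)$ by $F_n$. The equations are
\[(\omega+\mathsf cn-\kappa n^2)Q_n=\lambda\epsilon a^\alpha F_n.\]
Divide by $\kappa$, and regard $\epsilon a^\alpha/\kappa$ as the small parameter. The function $F$ is smooth away from $0$. So the implicit function theorem solves the equations with $n\ne0,1$, for $(\omega,\mathsf c)/\kappa$ near $(0,1)$. The solution is $Q=1$ when $\rho=0$, and hence $F_1/\rho$ is smooth. A second application solves the two remaining equations,
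\begin{equation}\label{disp}
\omega=\lambda\epsilon a^\alpha F_0,\qquad\omega+\mathsf c=\kappa+\lambda\epsilon a^\alpha F_1/\rho.
\end{equation}
We obtain $Q(z)=1+\rho e^{iz}+O(\epsilon)$.

\emph{Reduction to four modes.} Write perturbations in the form $e^{-i\omega t}w(t,y_1-t,y_2-(\mathsf c-1)t)$. The linearized equation becomes
\[\partial_tw=\cL w:=-i(\cA w+\lambda\epsilon a^\alpha F'(Q)w),\]
where $\cA$ is the Fourier multiplier
\begin{align*}
\cA(n)&=|n_1e_1+n_2\bq|^2-n_1-(\mathsf c-1)n_2-\omega\\
&=n_1(n_1-1)+\varkappa^2n_2(n_2-1)+O(\epsilon(1+|n|^2)).
\end{align*}
The real-linear operator $\cL$ commutes with $\partial=\partial_{y_1}-\partial_{y_2}$, so it preserves $\cH_0$ and $\cH_1$. Uniformly in $\varkappa$,
\[\|w\|_{H^{j+2}}\sim\|w\|_{H^j}+\|\varkappa^{-2}\cL w\|_{H^j}+\|\partial^2w\|_{H^j}.\]
It is therefore enough to prove $(i)$ in $L^2$.

Let $\pi_0$ be the projection on the four modes $n\in\{0,1\}^2$. On these modes $\cA(n)=O(\epsilon)$, and on all others $\cA(n)\ge1$. Thus $\cL=-i\cA'+O(\epsilon)$ on $L^2$, where $\cA'=\cA(1-\pi_0)$. The Riesz projection $\pi$ of $\cL$ for the disc of radius $1/2$ satisfies $\pi=\pi_0+O(\epsilon)$.

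The form $\Re\langle i\cL w,w\rangle$ is conserved. On $\ker\pi$ it is equivalent to $\|w\|_E^2=\langle(1+\cA')w,w\rangle$. Hence $e^{t\cL}(1-\pi)$ is uniformly bounded on $E$. Its real adjoint is $ie^{-t\cL}(1-\pi)i^{-1}$, so it is also uniformly bounded on the dual of $E$. By interpolation it is uniformly bounded on $L^2$. It remains to study the range of $\pi$.

\emph{The neutral modes.} The space $\pi\cH_0$ has real dimension four. Let $\rho>0$. Differentiating $W_0$ with respect to phase, translation, $a$ and $\rho$ gives four solutions $w$ which are affine in $t$. Their initial coefficients on the modes $(0,0)$ and $(1,1)$ are, up to positive factors,
\[(i,i\rho),\quad(0,i),\quad(1,\rho),\quad(0,1).\]
These are independent over $\R$, so $\cL^2=0$ on $\pi\cH_0$. By continuity this also holds for $\rho=0$. This proves the bound on $\cH_0$.

\emph{The unstable modes.} On $\pi\cH_1$ use the coordinates $(z_1,\bar z_2)$, where $\pi_0w=z_1e^{iy_1}+z_2e^{iy_2}$. In these coordinates $\partial$ is multiplication by $i$, so $\cL$ is a complex $2\times2$ matrix. By \eqref{disp} it equals
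\[-i\epsilon\begin{pmatrix}d_1&\lambda a^\alpha\beta(\rho)\\-\lambda a^\alpha\beta(\rho)&-d_2\end{pmatrix}+O(\epsilon^2),\]
where
\[d_1=\lambda a^\alpha(f_0-F_0),\qquad d_2=\lambda a^\alpha(f_0-F_1/\rho)-2d.\]
Here $f_0$ is the mean of $F_z(Q)$, and the real numbers $f_0,F_0,F_1$ are evaluated at $Q=1+\rho e^{iz}$. The symmetric part of the matrix has norm at most $\epsilon|\beta(\rho)|+O(\epsilon^2)$.

Choose $d$, independently of $\epsilon$ and $\varkappa$, so that $d_1+d_2=0$ at $(a,\rho)=(1,\rho_0)$. At this point the eigenvalues are $\epsilon(-id_1\pm\beta_0)+O(\epsilon^2)$. The eigenvectors are, in some order, $\bar z_2=\pm iz_1$ up to $O(\epsilon)$. Let $\gamma$ be the larger real part. Then $(i)$ follows from \eqref{key} for small $\epsilon$.

In $(ii)$ the initial value has $|z_2|=1$ and $|z_1|=\rho_0<1$, up to $O(\epsilon)$. So its growing component is bounded below. For a growing eigenvector $w$, the coefficient of $e^{iy_1}$ in $2|Q|^{\alpha-2}\Re(\bar Qw)$ is
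\[g_0z_1+g_1\bar z_2+O(\epsilon|z_1|)=(g_0\pm ig_1+O(\epsilon))z_1.\]
Here $g_0,g_1$ are the real Fourier coefficients of $|Q|^{\alpha-2}Q$ at $Q=1+\rho_0e^{iz}$. Finally $g_0>0$, because $\Re Q>0$. This proves $(ii)$.
\end{proof}

\medskip
\noindent\textbf{Step III. Construction of the packets.}

Fix an even integer $\ell$, large in terms of $N$ and $\alpha$. Put
\[\iota=|s|\ell^{-4},\qquad\delta=\iota/(20\ell),\qquad M=\lceil20\ell/\iota\rceil,\]
and take $\epsilon,d$ from Lemma \ref{wave}. For large $k$ define
\begin{gather*}
R_k=2^{\ell^k},\quad\Lambda_k=R_k^\iota,\quad\varkappa_k=\Lambda_{k+1}/\Lambda_k,\quad L_k=\Lambda_{k+1}^2,\quad\eta_k=\varkappa_k/L_k,\\
\gamma_k=\gamma(\varkappa_k),\qquad\vartheta_k=R_{k+1}^{-1-b},\qquad\vartheta_k'=R_{k+1}^{-9/10}.
\end{gather*}
Define $T_k$ by $\vartheta_ke^{\gamma_kT_k}=R_k^{-b}$, and let $\tau_k=T_k/\Lambda_k^2$. Packet $k$ will have speed roughly $R_k$ and internal frequency $\Lambda_k$. It will receive a signal of size $\vartheta_k$ and pass it on at time $\tau_k$.

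We write $A\lessapprox B$ for $A\le C'(\log R_k)^{C'}B$. The constant $C'$ may depend on $s$ and on the number of derivatives involved, but not on $k$. Since $\ell$ is large, every power $\Lambda_{k+2}^C$ below is at most $R_k^{|s|/10}$. In this step we usually omit the index $k$. We have $T\lessapprox1$ and
\begin{equation}\label{par}
e^{\delta\gamma T}\le\Lambda^{1/10},\qquad\vartheta e^{(1+\delta)\gamma T}\le\eta,\qquad\vartheta'e^{(1+\delta)\gamma T/2}\le R_{k+1}^{-1/3}\le\eta.
\end{equation}

We let $a$ and $\rho$ depend on a slow variable $X\in\R^N$. Let $\chi_0$ be smooth and nonincreasing, equal to $1$ for $r\le0$ and to $0$ for $r\ge1/2$. Let $\fb_0$ be smooth and nonincreasing on $r<4$, equal to $1$ for $r\le2$ and to $(4-r)/2$ for $r\geq3$. On the cube $\max|X_i|<\Lambda+4$ put
\begin{gather*}
\fb=\prod_i\fb_0(|X_i|-\Lambda),\qquad a=\fb^{3M},\\
\rho=\rho_0\prod_i\chi_0(|X_i|-\Lambda),\qquad\chi_1=\prod_i\chi_0(|X_i|-\Lambda-1).
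\end{gather*}
All profiles are extended by zero outside this cube. The set $\max|X_i|<\Lambda$ is called the \emph{plateau}.

For a profile $W(t,X,y)$ write $W[t,x]=W(t,x/L,x_1,\bq\cdot x)$. Choose rotations $O_k$ of the $(e_1,e_2)$-plane such that
\begin{equation}\label{match}
\Lambda_{k+1}O_{k+1}e_1=\Lambda_kO_k\bq_k.
\end{equation}
The \emph{packet} with profile $W$ is
\[U(t,x)=(\epsilon\Lambda^2)^{1/\alpha}\,W[\Lambda^2t,\Lambda O^{-1}x].\]
It satisfies $\cE(U)=0$ if
\begin{equation}\label{prof}
i\partial_tW+(\nabla_y+\eta\varkappa^{-1}\nabla_X)^2W=\lambda\epsilon F(W).
\end{equation}

Let $t_*\in[0,1]$. Let $Z,Z'$ be functions of $(X,y)$ such that, for all $l$ and $r$,
\begin{equation}\label{seed}
\|\nabla_X^l(Z,Z')\|_{H^r(\T^2)}\lessapprox a\fb^{-l},\qquad Z'(X,\cdot)\in\cH_0\ \text{ for $X$ near }\operatorname{supp}\rho.
\end{equation}
We insert the sum
\[W=\sum_{j\in\mathbb N^3,\ |j|\le M}\eta^{j_0}\vartheta^{j_1}(\vartheta')^{j_2}W_j\]
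into \eqref{prof}, with $W_0$ given by Lemma \ref{wave}. We expand $F$ about $W_0$ and compare powers of $(\eta,\vartheta,\vartheta')$. For each $X$ and $j\ne0$, this gives the linearized equation for $W_j$, with a source made of earlier terms. If $j_1=j_2=0$, we require $W_j(0)=0$. The other terms are defined for $t\ge t_*$. They vanish at $t_*$, except that $W_{(0,1,0)}(t_*)=Z$ and $W_{(0,0,1)}(t_*)=Z'$.

Let $W^-$ be the part of $W$ with $j_1=j_2=0$, and $W^+$ the part with $j_2=0$. Note that $W^-$ does not depend on $Z,Z'$, and that $W^+$ does not depend on $Z'$. Let $U_k,U_k^\pm$ be the packets with profiles $W,W^\pm$.

\begin{lem}\label{wkb}
For $t\le T+1$ and all $l,r$,
\begin{equation}\label{Wj}
\|\nabla_X^lW_j\|_{H^r(\T^2)}\lessapprox a\,\fb^{-j_0-l}e^{(1+\delta)(j_1+j_2/2)\gamma t}.
\end{equation}
For large $k$ and $t\le\tau_k+\Lambda_k^{-2}$, the three packets satisfy $|U|^\alpha\le2^\alpha\epsilon\Lambda_k^2$. They are supported in $|x|\lesssim L_k$, and their $C^2$ norms are at most $\Lambda_{k+1}^C$. Moreover
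\begin{gather}
\|\cE(U_k)\|_{p'}+\|\cE(U_k^\pm)\|_{p'}\le R_{k+1}^{-9},\qquad\|U_k(t)-U_k^+(t)\|\le R_{k+1}^{-1/4},\label{res}\\
\|\cE(U_k^-)(t)\|_{L^{p'}(\R^N)}\le\Lambda_k^{-1}t^{(M-1)/2}.\label{res0}
\end{gather}
\end{lem}
\begin{proof}
We prove \eqref{Wj} by induction on $|j|$ and, for fixed $j$, on $l$. It holds for $W_0$. The source for $W_j$ consists of the following terms:
\begin{itemize}
\item $\varkappa^{-1}\nabla_y\cdot\nabla_XW_{j-(1,0,0)}$ and $\varkappa^{-2}\Delta_XW_{j-(2,0,0)}$;
\item $F^{(n)}(W_0)(W_{j^1},\dots,W_{j^n})$, with $n\ge2$ and nonzero indices whose sum is $j$.
\end{itemize}
The operator $\varkappa^{-1}\nabla_y$ has bounded coefficients, and $|F^{(n)}(W_0)|\lesssim a^{1-n}$. So the source obeys the bound \eqref{Wj}. So do the terms produced when $\nabla_X$ falls on $F'(W_0)$.

Now use Duhamel's formula and Lemma \ref{wave}$(i)$. If $j_1+j_2/2\ge1$, the general bound on $S$ suffices. If $j_1=j_2=0$, everything depends on $y$ only through $y_1+y_2$, and so lies in $\cH_0$. If $(j_1,j_2)=(0,1)$, everything lies in $\cH_0$ for $X$ near $\operatorname{supp}\rho$, and for other $X$ we use the bound for $\rho=0$. This proves \eqref{Wj}.

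By \eqref{par}, the term of index $j$ in $W$ is $\lessapprox a(\eta/\fb)^{|j|}$. This gives the bounds on the size of the packets, time derivatives being estimated from the equations. The second bound in \eqref{res} follows from \eqref{Wj} and \eqref{par}.

We turn to the error in \eqref{prof}. Its linear part is $\lessapprox a\eta^{M+1}\fb^{-M-2}$. Where $\fb\ge\eta^{1/2}$, Taylor's formula bounds its nonlinear part by $\lessapprox a(\eta/\fb)^{M+1}$. Where $\fb\le\eta^{1/2}$, each nonlinear term is separately $\lessapprox\fb^{2M}\le\eta^M$. So the error is $\lessapprox\eta^M$, which gives \eqref{res}.

For $j_1=j_2=0$ and $t\le1$, the induction gives an additional factor $t^{j_0/2}$ in \eqref{Wj}. Repeating the last paragraph with $\eta t^{1/2}$ in place of $\eta$, we find that the error of $W^-$ is $\lessapprox(\eta t^{1/2})^{M-1}$. Since $\eta_k\Lambda_k=\Lambda_{k+1}^{-1}$, rescaling gives \eqref{res0}.
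\end{proof}

Call $\zeta$ a \emph{signal} for packet $k$ if it is holomorphic in $|z|<5$, with $|\zeta(0)|=1$ and $|\zeta-\zeta(0)|\le1/\Lambda_k$. From now on $W^+$ is built from
\begin{equation}\label{Z}
Z=-2i\lambda\chi_1W^-\,\Re\big(\zeta(|W^-|^2)e^{iy_2}\big)\big|_{t=t_*}.
\end{equation}
This satisfies \eqref{seed} uniformly in $\zeta$. The next lemma describes the effect of the packet in a collision.

\begin{lem}\label{read}
There is $A_0>0$, independent of $k$, such that the following holds for large $k$, uniformly in $\zeta$ and $t_*$. If $0<A\le A_0$ and $|x_i|<L\Lambda$ for $i\ne2$, then
\[\int_\R h\big(A,|W^\pm[T,x+re_2]|\big)\,dr=\Theta^\pm(x_1,\log A)+O(R_k^{-4}).\]
The real functions $\Theta^\pm$ are $2\pi$-periodic in $x_1$. They and all their derivatives are $\lessapprox L\Lambda$. The function $\Theta^-$ does not depend on $x_1$. The coefficient of $e^{ix_1}$ in $\Theta^+$ is $\Xi(A^2)$, where $\Xi$ is holomorphic in $|z|\le A_0^2$ and
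\begin{equation}\label{Xi}
|\Xi(z)|\le L\Lambda^{6/5}R_k^{-b},\qquad|\Xi(0)|\gtrsim L\Lambda R_k^{-b}.
\end{equation}
Finally,
\begin{equation}\label{low}
\|U_k^+(t)-U_k^-(t)\|\ge R_k^{-1}\qquad\text{if }|t-\tau_k|\le\Lambda_k^{-2}.
\end{equation}
\end{lem}
\begin{proof}
The construction of the $W_j$ is local in $X$. This has four consequences:
\begin{itemize}
\item where $|X_i|<\Lambda$ for all $i\ne2$, the profiles $W^\pm$ depend on $X$ only through $X_2$;
\item $W^+=W^-$ outside $\operatorname{supp}\chi_1$;
\item $W^-$ is independent of $y$ outside $\operatorname{supp}\rho$;
\item $W^-=W_0$ on the plateau.
\end{itemize}
We split the integral into three parts by smooth cutoffs in $X_2$.

\emph{The part $|X_2|\le\Lambda+7/2$.} Here $|W^\pm|\ge2A_0$ for a suitable $A_0$. By \eqref{H} and \eqref{Wj}, the integrand is a smooth function of $(X_2,y,\log A)$ with derivatives $\lessapprox1$. Along the line of integration $y_1=x_1$ is fixed, $y_2$ moves with speed at least $1$, and $X_2$ moves with speed $1/L$. By repeated integration by parts we may replace the integrand by its mean in $y_2$, with an error smaller than any power of $1/L$. The resulting integral has the stated bounds. For $W^-$, which depends on $y$ only through $y_1+y_2$, it does not depend on $x_1$.

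\emph{The part $\fb\le2\eta^{1/2}$.} Here $|h|\lesssim|W^-|^{\alpha_1}\lessapprox\eta^{M\alpha_1}$. The contribution is $O(R_k^{-4})$.

\emph{The part $|X_2|\ge\Lambda+3$, $\fb\ge\eta^{1/2}$.} Here the integrand does not depend on $y$ or on the sign. Put $\psi=-\log|W^-|$. By \eqref{Wj}, we have $\psi=-3M\log\fb+o(1)$, and this may be differentiated any number of times in $\log\fb$. So $\psi$ is a coordinate on each of the two components. The contribution is
\[L\int h(A,e^{-\psi})J(\psi)\,d\psi=LA^\alpha\int h(1,e^{-v})J(v-\log A)\,dv,\]
where $J$ is supported in $\psi\ge0$ and has all derivatives $\lessapprox1$. Derivatives in $\log A$ fall on $A^\alpha J$ only, and
\[A^\alpha\int_{\log A}^\infty|h(1,e^{-v})|\,dv\lesssim1.\]
This gives the bounds on $\Theta^\pm$.

Only the first part contributes to $\Xi$. With $\tilde h(z,B)=B^\alpha H(z/B^2)$,
\[\Xi(z)=\frac L{(2\pi)^2}\int_{|X_2|\le\Lambda+2}\int_{\T^2}\big(\tilde h(z,|W^+|)-\tilde h(z,|W^-|)\big)e^{-iy_1}\,dy\,dX_2.\]
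By \eqref{Wj} and \eqref{par}, for $|t-T|\le1$,
\[|W^+-W^-|+\eta^{-1}|W^+-W^--\vartheta W_{(0,1,0)}|\lessapprox\Lambda^{1/10}R_k^{-b}.\]
This gives the upper bound in \eqref{Xi}. It also shows that the region $|X_2|\ge\Lambda$ contributes $\lessapprox L\Lambda^{1/10}R_k^{-b}$ to $\Xi(0)$.

On the plateau $W_{(0,1,0)}=S(t,t_*)Z$ is independent of $X$. Replacing $\zeta$ by $\zeta(0)$ changes $\vartheta W_{(0,1,0)}$ by $\lessapprox\Lambda^{-9/10}R_k^{-b}$. So, by Lemma \ref{wave}$(ii)$, the contribution of the plateau to $\Xi(0)$ has modulus $\gtrsim L\Lambda R_k^{-b}$. This proves \eqref{Xi}. For the same reason $\|W^+-W^-\|_{L^2(\T^2)}\gtrsim R_k^{-b}$ on the plateau, which implies \eqref{low}.
\end{proof}

\medskip
\noindent\textbf{Step IV. The cascade.}

\emph{The background.} Let $\phi_0$ be a finite linear combination of functions $g^{3M}$, where the $g\in C_c^\infty$ are nonnegative and have disjoint supports. Such $\phi_0$ are dense in $L^2$, and hence in $H^s$. On each support repeat the proof of \eqref{res0}, with $W_0=\phi_0e^{-i\lambda t|\phi_0|^\alpha}$, $\fb=g$, $\eta=1$ and no variable $y$. The linearized flow is then that of an ordinary differential equation, and it is bounded for $t\le1$. We obtain a $C^2$ function $U_*$, supported in $\operatorname{supp}\phi_0$, with
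\[U_*(0)=\phi_0,\qquad|\cE(U_*)(t)|\lesssim t^{(M-1)/2}.\]
Let $k_0$ be large in terms of $s$ and $\phi_0$, and let $n>k_0$.

\emph{Signals and speeds.} Put
\[m_k=R_k^{N+10},\qquad\tau_{k+1}^\pm=\tau_{k+1}\pm m_k^{C_0}/R_{k+1}.\]
For packet $n$ take $t_*=0$ and $\zeta_n=1$. For $k=n-1,\dots,k_0$ take $t_*=\Lambda_k^2\tau_{k+1}^+$, and define recursively
\begin{equation}\label{rec}
\zeta_k(z)=\frac{\Xi_{k+1}(\varkappa_k^{-4/\alpha}z)}{|\Xi_{k+1}(0)|},\qquad V_{k+1}=\frac{\epsilon\Lambda_{k+1}|\Xi_{k+1}(0)|}{2\vartheta_k}.
\end{equation}
By \eqref{Xi} and Cauchy's estimate, $|\zeta_k-\zeta_k(0)|\lesssim\varkappa_k^{-2}\Lambda_{k+1}^{1/5}$. So $\zeta_k$ is a signal. Also by \eqref{Xi},
\begin{equation}\label{V}
R_{k+1}\le V_{k+1}\le R_kR_{k+1}.
\end{equation}
Finally set $V_{k_0}=R_{k_0}$.

\emph{Trajectories.} Let $\nu_k=O_ke_2$. By \eqref{match}, $\nu_k\cdot\nu_{k+1}\to0$. Starting from $\xi_{k_0-1}=0$ and $x_{k_0-1}=0$, put
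\begin{gather*}
\xi_k=\xi_{k-1}+V_k\nu_k,\qquad x_k(t)=x_{k-1}(t)+2V_k(t-\tau_k)\nu_k,\\
\cG_kU=e^{i(\xi_k\cdot x-|\xi_k|^2t)}U(t,x-x_k(t)),\\
\cU_k^\pm=\cG_kU_k^\pm+\sum_{k_0\le j<k}\cG_jU_j^-+U_*.
\end{gather*}
For $j<k$ and $0\le t\le\tau_{k+1}^+$ we have $x_k(t)-x_j(t)=-2V_k\tau_k(\nu_k+o(1))$, and $V_k\tau_k\ge R_k^{1/2}\gg L_{k+1}$. Packets $k$ and $k+1$ lie within $O(L_{k+1})$ of the line $x_k(t)+\R\nu_{k+1}$. At these times the lower packets and $U_*$ therefore stay outside this tube. Packets $k$ and $k+1$ are disjoint from each other for $t\le\tau_{k+1}^-$.

It follows that the summands of $\cU_k^\pm$ have disjoint supports for $t\le\tau_k^-$. Since $\tau_k\le1/\Lambda_k$, estimates \eqref{res} and \eqref{res0} give
\begin{equation}\label{resU}
\|\cE(\cU_k^\pm)\|_{p'}\le R_{k+1}^{-8}\qquad\text{up to time }\tau_k^-.
\end{equation}
The same holds if $U_k^\pm$ is replaced by $U_k$.

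\emph{The data.} Let $\phi_n^\pm=\cU_n^\pm(0)$. Each packet has $H^1$ norm at most $R_k^{|s|/10}$, and $|\xi_k|\ge R_k/2$. Hence
\begin{equation}\label{data}
\|\cG_kU_k^-(0)\|_{H^s}\le R_k^{-|s|/2},\qquad\|\phi_n^+-\phi_n^-\|\le R_{n+1}^{-1}.
\end{equation}
In particular the $\phi_n^\pm$ lie in a fixed ball of $H^s$, and Proposition \ref{apriori} applies to $u=\Phi(\phi_n^\pm)$.

Put $K_k=R_{k+1}^{1/2}$. The part of $\phi_n^\pm$ made of $\phi_0$ and of the packets up to $k$ has $H^1$ norm at most $R_k^2$. A packet $j>k$ contributes at most $R_j^{-1/2}$ to $\|P_{32K_k}\phi_n^\pm\|$. So the hypothesis of \eqref{gap} holds at $K=K_k$. Since $\ell$ is large,
\begin{equation}\label{gap2}
\|\cE(P_{K_k}u)\|_{p'}\le R_k^{-3}\qquad\text{on }[0,1].
\end{equation}

\begin{clm}\label{claim}
For $k_0\le k\le n$, the solution $u=\Phi(\phi_n^\pm)$ satisfies
\[\|(P_{K_k}u-\cU_k^\pm)(\tau_k^-)\|\le R_k^{-3}.\]
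\end{clm}
\begin{proof}
We shall apply Lemma \ref{stab} with $A=2^\alpha\epsilon\Lambda_k^2$ and $|I|\le\tau_k$. We have $\gamma_kT_k\le(1+b)\log R_{k+1}$ and $\gamma_k\ge(1-b)\epsilon\beta_0$. So \eqref{key} gives
\begin{equation}\label{gron}
e^{(\alpha/2+b)A|I|}\le R_{k+1}^{\mu-3b}.
\end{equation}
The case $k=n$ follows from Lemma \ref{stab}, \eqref{resU} and the bound $\|\cU_n^\pm(t)\|_{H^1}\le R_n^2$.

Assume the claim for $k+1$. Apply $\cG_k^{-1}$ and move the origin of time to $\tau_{k+1}$. Up to a constant phase, $\cG_k^{-1}\cG_{k+1}$ becomes the transformation $\cG$ of Step I, with $V=V_{k+1}$ and $\nu=\nu_{k+1}$. The functions $f=\cG_k^{-1}\cU_k^-$ and $g=U_{k+1}^\pm$ have support radius, $C^2$ norm and $[\,\cdot\,]$ norm at most $m_k/2$.

Take $t_0=m_k^{C_0}/R_{k+1}$. By the induction hypothesis, \eqref{res}, \eqref{resU} and \eqref{gap2}, Lemma \ref{kick} applies to $\cG_k^{-1}P_{K_{k+1}}u$, with $m=Vt_0\le R_k^C$. Next, Lemma \ref{sep} applies from time $\tau_{k+1}^+$ to time $\tau_k^-$, with
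\[m=m_k,\quad\eta_0=R_k^CV^{-\mu},\quad\psi_1=f(t_0)+\cK_1/V,\quad\psi_2=g(t_0)+\cK_2/V.\]
Returning to the original variables, we obtain on $[\tau_{k+1}^+,\tau_k^-]$ a decomposition
\begin{equation}\label{dec}
\begin{gathered}
P_{K_{k+1}}u=\cG_kv_1+\cG_{k+1}v_2+w,\qquad\|v_i\|_{L^\infty H^1}\le R_k^C,\\
\|\cE(v_1)\|_{p'}+\|w\|_\cY\le R_{k+1}^{-\mu+b},\qquad v_1(\tau_{k+1}^+)=\psi_1.
\end{gathered}
\end{equation}

We now identify $\cK_1$. It vanishes on the lower packets and on the support of $U_*$, because they lie outside the tube swept by packet $k+1$. On packet $k$ we use Lemma \ref{read} at level $k+1$, together with the homogeneity of $h$. By \eqref{match}, the variable $y_1$ of packet $k+1$ is the variable $y_2$ of packet $k$. Therefore, up to $O(R_{k+1}^{-3})$ in $L^2$, the function $\cK_1/V$ is the packet at level $k$ with profile
\[\Gamma=-i\lambda\frac{\epsilon\Lambda_{k+1}}{2V_{k+1}}\,W^-\,\Theta_{k+1}^\pm\big(y_2,\log(\varkappa_k^{-2/\alpha}|W^-|)\big)\Big|_{t=t_*}.\]
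Here $W^-$ belongs to packet $k$. With the same accuracy we may multiply $\Gamma$ by $1-\chi_0(\eta_k^{-1/2}\fb-1)$. On the support of this factor $\fb\ge\eta_k^{1/2}$. There every derivative of $\log|W^-|$, of order $l$ in $X$, is $\lessapprox\fb^{-l}$.

Write the modified profile as $\vartheta_kZ+\vartheta_k'Z'$. For the sign $+$, let $Z$ be given by \eqref{Z} with $\zeta=\zeta_k$. For the sign $-$, let $Z=0$. The bounds on $Z'$ in \eqref{seed} follow from Lemma \ref{read}, because $\Lambda_{k+1}^2L_{k+1}/V_{k+1}\le\vartheta_k'$. Their constants do not depend on $k$ or $n$, since Lemma \ref{read} is uniform in the signal.

As $W^-$ depends on $y$ only through $y_1+y_2$, the $\cH_1$ component of $\Gamma$ comes from the harmonics $e^{\pm iy_2}$ of $\Theta_{k+1}^\pm$. By \eqref{rec}, this component is exactly $\vartheta_kZ$ near $\operatorname{supp}\rho$. So $Z'\in\cH_0$ there, and \eqref{seed} holds.

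Let $U_k$ be the packet built from this pair $Z,Z'$. The function $\cU=\cU_k^-+\cG_k(U_k-U_k^-)$ satisfies \eqref{resU}. At time $\tau_{k+1}^+$ it equals $\cG_kv_1$ up to $O(R_{k+1}^{-3})$. Lemma \ref{stab}, \eqref{dec} and \eqref{gron} give
\[\|(\cG_kv_1-\cU)(\tau_k^-)\|\lesssim R_{k+1}^{-2b}.\]
By \eqref{res} we have $\|(\cU-\cU_k^\pm)(\tau_k^-)\|\le R_{k+1}^{-1/4}$. The $H^1$ bounds in \eqref{dec} give
\[\|(P_{K_k}u-\cG_kv_1)(\tau_k^-)\|\le R_k^CR_{k+1}^{-1/2}.\]
Since $\ell$ is large, the sum of these three errors is at most $R_k^{-3}$. This proves the claim.
\end{proof}

\emph{Conclusion.} The speeds $V_k$ depend on $n$, but they stay in the compact intervals \eqref{V}. Along a subsequence each of them converges. The packets $U_k^-$, the times $\tau_k^-$ and the frequencies $K_k$ do not depend on $n$. By \eqref{data}, the sequences $\phi_n^+$ and $\phi_n^-$ converge in $H^s$ to one and the same $\phi$, and
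\[\|\phi-\phi_0\|_{H^s}\le\sum_{k\ge k_0}R_k^{-|s|/2}.\]
Since $k_0$ can be taken arbitrarily large, the data $\phi$ so obtained are dense in $H^s$.

By Theorem \ref{th1}$(ii)$, along a further subsequence $\Phi(\phi_n^\pm)$ converge to global solutions $u^\pm$ with datum $\phi$. Claim \ref{claim} and \eqref{low} give
\[\|P_{K_k}(u^+-u^-)(\tau_k^-)\|\ge R_k^{-1}-2R_k^{-3}>0\qquad\text{for all }k\ge k_0.\]
As $\tau_k^-\downarrow0$, this proves $(iii)$. Finally, by Theorem \ref{known} and \eqref{str}, we may replace each $\phi_n^\pm$ by an element of $C_c^\infty$ that is sufficiently close to it in $L^2$. The proof of Theorem \ref{th2} is complete.\qed

\end{document}
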